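# Parallel Sampling via Counting Takes $\widetilde\Theta(\sqrt n)$ Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, the number of adaptive rounds needed to sample from an arbitrary distribution on $[q]^n$ with a counting oracle. We give an exact sampler that uses $O(\sqrt{n\log q})$ rounds and $O(n)$ conditional marginal queries in expectation. With polynomially many queries it saves a further factor of $\sqrt{\log n}$. We also prove that every sampler making polynomially many exact counting queries needs $\Omega(\sqrt n/\log^3 n)$ rounds, even for $q=2$ and constant total variation error. The best previous bounds were $O(\sqrt{n\log q}\,\log^3 n)$ and $\widetilde\Omega(n^{1/3})$.

## 1. Introduction

Let $X\sim\mu$, where $\mu$ is a distribution on $[q]^n$ and $q\ge2$. A *counting query* returns $\Pr[X_S=x_S]$ for a chosen set $S$ and assignment $x_S$. A *marginal query* returns the law of $X_i$ given $X_S=x_S$, with an arbitrary answer if that event has probability zero. A marginal query can be answered by $q$ simultaneous counting queries.

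Queries are made in rounds, and each round may depend on all earlier answers. We ask how many rounds are needed to sample from $\mu$. Logarithms are natural unless a base is shown.

### Previous results

Anari, Gao and Rubinstein [1] gave an exact sampler using $O(n^{2/3}\operatorname{polylog}(n,q))$ rounds and $O(n)$ marginal queries in expectation. They also proved that $\Omega((n/\log n)^{1/3})$ rounds are necessary with polynomially many queries.

Anari, Baronio, Chen, Haqi, Koehler, Li and Vuong [2] improved the upper bound to $O(\sqrt{n\log q}\,\log^3n)$ rounds, with $O(n\log n)$ marginal queries, both in expectation. To our knowledge, this upper bound and the lower bound of [1] were the best known. For the related model of approximate diffusion scores, Kou and Wang [3] recently proved a lower bound with the same exponent $1/3$ for near-isotropic targets.

### New results

**Theorem 1.** For every integer $w\ge2$, there is an algorithm that samples exactly from any distribution on $[q]^n$ using, in expectation,
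$$O\left(1+\sqrt{\frac{n\log q}{\log w}}\right)\ \text{rounds}\qquad\text{and}\qquad O(wn)\ \text{marginal queries.}$$

With $w=2$, this improves on [2] by a factor of $\log^3n$ in rounds and $\log n$ in queries. With $w=\lceil n^{0.01}\rceil$, it gives $O(\sqrt{n/\log n})$ rounds for constant $q$, and $O(\sqrt n)$ rounds for polynomial $q$.

Our main result is that the exponent $1/2$ is optimal.

**Theorem 2.** There is an absolute constant $c>0$ with the following property. Let $T\ge n$ and
$$1\le r\le \frac{c\sqrt n}{(\log n\,\log T)^{3/2}}.$$
For every randomized algorithm making at most $T$ exact counting queries in at most $r$ rounds, there is a target distribution on $\{\pm1\}^n$ for which the output has total variation error $1-o(1)$.

Throughout, $o(1)$ refers to $n\to\infty$, uniformly in the other parameters. Computation between rounds is unrestricted.

By truncation and Markov's inequality, Theorem 2 extends to bounds in expectation, for any fixed error less than $1$. It also applies to every $q\ge2$ and to marginal queries, since the hard distribution uses only two symbols. So with polynomially many marginal queries, the optimal number of rounds is $\sqrt n$ up to $\operatorname{polylog}(n,q)$ factors. For $q=2$ it lies between
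$$\Omega\big(\sqrt n/\log^3n\big)\qquad\text{and}\qquad O\big(\sqrt{n/\log n}\big).$$

### Ideas and credit

The sampler (Section 2) uses the random order and product drafts of [1], and verifies whole sequences as in [2]. Its verification step is the block verification rule of Sun et al. [4], with a raised threshold. We view this rule as sampling up to a stopping time, and apply the entropy argument behind the pinning lemma [5, 6] at stopping times.

The lower bound has two independent parts.

* Section 3 shows that, after a small random perturbation of the target, exact queries can be simulated by approximate queries with no extra rounds. Its key lemma is inspired by partial identification [8] and rank concentration [9].
* Section 4 proves the lower bound for approximate queries. A sample is a noisy encoding of a large clique in a hidden random graph, and each round can extend the known cliques only slightly. Random codebooks at many rates also appear in the diffusion lower bounds [3, 7]. Our oracle uses randomly shifted rounding, as in [10].

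Auxiliary notation is local to each section.

## 2. The sampler

### 2.1 Sampling up to a stopping time

Let $P$ be a distribution on $[q]^b$, and let $\nu=\nu_1\otimes\dots\otimes\nu_b$ be the product of its marginals. For a string $y$ of length at most $b$, write $P(y)$ and $\nu(y)$ for its probabilities as a prefix. When $\nu(y)>0$, put $\Lambda(y)=P(y)/\nu(y)$.

**Lemma 3.** Let $X\sim P$, let $u$ be independent and uniform on $(0,1)$, and set
$$\tau=\min\big(\{j:\Lambda(X_{\le j})>w/u\}\cup\{b\}\big).$$
One can sample $X_{\le\tau}$ exactly using $O(1)$ rounds and $O(wb)$ marginal queries to $P$, in expectation.

*Proof.* One round gives $\nu$. Let $\Lambda^*(y)$ be the maximum of $w$ and the values of $\Lambda$ on all prefixes of $y$, including $y$. Put $f(y)=\Lambda(y)/\Lambda^*(y)\in[0,1]$, so that $f(\emptyset)=1/w$. For $|y|=j<b$, define
$$\rho(y,a)=\big(f(y)P(a\mid y)-\nu_{j+1}(a)\big)_+,\qquad \rho(y)=\sum_a\rho(y,a).$$
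These vanish if $P(y)=0$, whatever the oracle returns for $P(\cdot\mid y)$. For $|y|=b$, put $\rho(y)=f(y)$. Since $\nu_{j+1}(a)f(ya)=\min\{\nu_{j+1}(a),\,f(y)P(a\mid y)\}$, we have
$$\mathbb E_{a\sim\nu_{j+1}}f(ya)=f(y)-\rho(y).\tag{1}$$

A *trial* draws $Y\sim\nu$ and queries all the laws $P(\cdot\mid Y_{\le j})$ in one round. It then marks each $j\in\{0,\dots,b\}$ independently with probability
$$\frac{\rho(Y_{\le j})}{1-f(Y_{\le j})+\rho(Y_{\le j})},\qquad\text{where }0/0=0.$$
If nothing is marked, the trial fails. Otherwise let $j$ be the largest mark. If $j=b$, return $Y$. If $j<b$, return $Y_{\le j}$ followed by a symbol $a$ drawn proportionally to $\rho(Y_{\le j},a)$.

By (1) and backward induction on $j$, conditionally on $Y_{\le j}=y$, some index at least $j$ is marked with probability $f(y)$, and $j$ is the largest mark with probability $\rho(y)$. In particular, a trial succeeds with probability $1/w$.

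Condition on success. The probability of having largest mark $|y|<b$ and returning $ya$ is
$$w\,\nu(y)\rho(y,a)=P(ya)\left(\frac w{\Lambda^*(y)}-\frac w{\Lambda^*(ya)}\right).$$
This is the probability that $X$ begins with $ya$ and first crosses the threshold $w/u$ there. The probability of having largest mark $b$ and returning $y$ is $P(y)\,w/\Lambda^*(y)$. This is the probability that $X=y$ and the threshold is never crossed. Thus a successful trial has the required law.

Run $w$ independent trials per round and use the first success. Each round succeeds with probability at least $1-1/e$. ∎

### 2.2 Proof of Theorem 1

Permute the coordinates uniformly at random, and index them in the new order. Split them into consecutive blocks of length
$$\theta=\min\Big\{n,\ \Big\lceil\sqrt{n\log w/\log q}\,\Big\rceil\Big\},$$
with the last block possibly shorter. Repeatedly apply Lemma 3 to the law of the unsampled part of the current block, conditioned on everything sampled so far, and append the resulting *segment*.

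Consider also the following process. Draw $X\sim\mu$ and independent uniform $u_1,u_2,\dots$, and cut $X$ into segments by the rule of Lemma 3, using $u_k$ for segment $k$. The event that the first $k$ segments take given values depends only on their coordinates and on $u_1,\dots,u_k$. This process therefore has the same transition probabilities as the algorithm. So the algorithm is exact, and we may analyze the process instead.

Let $0=\tau_0<\dots<\tau_N=n$ be the cut points, and put $\tau_k=n$ for $k>N$. Let $\mathcal F_j$ be generated by the permutation, all the $u_k$, and $X_{\le j}$. The $\tau_k$ are stopping times for this filtration. Let $\Lambda_k$ be the likelihood ratio $\Lambda$ of segment $k$. We claim that
$$\mathbb E\sum_{k\le N}\log\Lambda_k\le(\theta-1)\log q.\tag{2}$$

For $j<i$, let $p_{i,j}$ be the law of $X_i$ given $\mathcal F_j$. It is a martingale in $j$. Because the order is random, the expected entropy $H_j=\mathbb E\,H(p_{i,j})$ does not depend on $i>j$. The sequence $H_j$ is nonincreasing and lies in $[0,\log q]$.

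Let $a(i)$ be the last cut point less than $i$, and let $b(i)\le a(i)$ be the last multiple of $\theta$ less than $i$. Since $a(i)$ is $\mathcal F_{i-1}$-measurable,
$$\mathbb E\sum_{k\le N}\log\Lambda_k=\sum_i\mathbb E\log\frac{p_{i,i-1}(X_i)}{p_{i,a(i)}(X_i)}=\sum_i\mathbb E\,\mathrm{KL}(p_{i,i-1}\,\|\,p_{i,a(i)}).$$
Fix $i$, and let $\tau'_k=\min\{i-1,\max\{b(i),\tau_k\}\}$. By optional sampling,
$$\mathbb E\,\mathrm{KL}(p_{i,\tau'_k}\,\|\,p_{i,\tau'_{k-1}})=\mathbb E\,H(p_{i,\tau'_{k-1}})-\mathbb E\,H(p_{i,\tau'_k}).$$
These divergences are nonnegative, and on every outcome one of the pairs $(\tau'_{k-1},\tau'_k)$ equals $(a(i),i-1)$. Summing over $k$ gives
$$\mathbb E\,\mathrm{KL}(p_{i,i-1}\,\|\,p_{i,a(i)})\le H_{b(i)}-H_{i-1}.$$
In the sum over $i$, each difference $H_j-H_{j+1}$ occurs at most $\theta-1$ times. This proves (2).

Given the permutation, the earlier segments and $u_k$, the possible values of segment $k$ form a prefix-free set. The conditional expectation of $1/\Lambda_k$ is the total $\nu$-probability of this set, so it is at most $1$. Hence (2) remains true with $\log z$ replaced by $\psi(z)=\log z+1/z-1$.

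The function $\psi$ is nonnegative, and $\psi(z)\ge\frac14\log z$ for $z\ge2$. Every segment that does not finish a block has $\Lambda_k>w$. Therefore
$$\mathbb EN\le\Big\lceil\frac n\theta\Big\rceil+\frac{4(\theta-1)\log q}{\log w}=O(n/\theta),$$
where we used $\theta(\theta-1)\le2n\log w/\log q$. Given the past, each segment costs $O(1)$ rounds and $O(w\theta)$ queries in expectation. Theorem 1 follows. ∎

## 3. Simulating exact queries by approximate queries

Write a subcube of $\{\pm1\}^n$ as a string $Q\in\{+1,-1,0\}^n$, where $0$ marks a free coordinate. The distance between subcubes is the Hamming distance between these strings. For a signed measure $\mu$, not necessarily normalized, write $\mu(g)=\sum_x\mu(x)g(x)$ and $\mu(Q)=\mu(\mathbf 1_Q)$. An *exact query* returns $\mu(Q)$.

Call $\mu$ *smooth* if it is strictly positive and $\mu(x)\le3\mu(x')$ for all neighboring points $x,x'$. A smooth measure satisfies
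$$\mu(Q')\le4^{\operatorname{dist}(Q,Q')}\mu(Q).\tag{3}$$
An *$\varepsilon$-oracle* for $\mu$ is a function $\hat\mu$ on subcubes with $|\log\hat\mu(Q)-\log\mu(Q)|\le\varepsilon$ for all $Q$. We assume that algorithms respect their budgets on every sequence of answers, halting with an arbitrary output if necessary.

**Proposition 4.** Let $D\ge1$ be an integer and let $M=(10n)^{2D}$. To each smooth $\mu$ one can associate a random signed measure $\tilde\mu$ with the following properties.

**(a)** With probability at least $1-1/M$, we have $|\tilde\mu(x)-\mu(x)|\le\mu(x)/M$ for every $x$.

**(b)** Let $\mathcal A$ make fewer than $(3/2)^D$ exact queries in $r\le n$ rounds. There is an algorithm $\mathcal A'$, making at most $M$ queries in each of $r$ rounds, such that the following holds for every smooth $\mu$ and every $M^{-8}$-oracle $\hat\mu$ for $\mu$. The output law of $\mathcal A'$ on $\hat\mu$ is within total variation $O(1/M)$ of the output law of $\mathcal A$ on $\tilde\mu$, averaged over $\tilde\mu$.

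The difficulty is that an algorithm might cancel the perturbation by taking linear combinations of its answers. The next lemma lets us rule this out.

### 3.1 Sparse combinations of subcubes

Let $e_+,e_-$ be the point indicators on $\{\pm1\}$, and let $e_0=e_++e_-$. Then $\mathbf 1_Q=\bigotimes_i e_{Q_i}$. Any two of $e_+,e_-,e_0$ form a basis, in which the third has coefficients $\pm1$.

For distinct symbols $a,b$, let $P_i^{a,b}$ be the linear operator that acts in coordinate $i$ by fixing $e_a$ and killing $e_b$. Call these $6n$ operators *elementary*. Note that $I-P_i^{a,b}=P_i^{b,a}$. An elementary operator sends each $\mathbf 1_Q$ to $0$ or to some $\pm\mathbf 1_{Q'}$ with $\operatorname{dist}(Q,Q')\le1$.

Let $\mathcal L_D$ be the set of products of at most $D$ elementary operators, including the identity. Then $|\mathcal L_D|\le(7n)^D$. Define
$$\|g\|_{\mu,D}=\max_{L\in\mathcal L_D}|\mu(Lg)|.$$
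For a set $\mathcal Q$ of subcubes, $\operatorname{span}\mathcal Q$ denotes the span of their indicators.

**Lemma 5.** Let $D\ge0$ and $|\mathcal Q|<(3/2)^D$. There is a list $\mathcal B$ of subcubes, with numbers $m_B\ge1$ satisfying $\sum_Bm_B\le(5n)^D$, that depends only on $\mathcal Q$ and $D$ and has the following property. For every smooth $\mu$, every $g\in\operatorname{span}\mathcal Q$ can be written as
$$g=\sum_{B\in\mathcal B}\beta_B\mathbf 1_B\qquad\text{with}\qquad|\beta_B|\,\mu(B)\le m_B^2\,\|g\|_{\mu,D}.$$

*Proof.* We use induction on $D$, allowing repetitions in lists. If $\mathcal Q$ is empty, as it must be when $D=0$, take the empty list.

Otherwise, let $c_i$ be a most frequent symbol in coordinate $i$ among the members of $\mathcal Q$. Fix a symbol $b_i\ne c_i$ and put $\Delta_i=P_i^{b_i,c_i}$. This operator kills at least a third of the indicators in $\mathcal Q$. So it maps $\operatorname{span}\mathcal Q$ into $\operatorname{span}\mathcal Q_i$ for a set $\mathcal Q_i$ of fewer than $(3/2)^{D-1}$ subcubes.

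Let $\mathcal B_i$ be the list for $\mathcal Q_i$ given by induction. Since $\|\Delta_ig\|_{\mu,D-1}\le\|g\|_{\mu,D}$,
$$\Delta_ig=\sum_{B\in\mathcal B_i}\beta_B\mathbf 1_B,\qquad|\beta_B|\mu(B)\le m_B^2\|g\|_{\mu,D}.\tag{4}$$

Independently for each $i$, choose $a_i$ uniformly from the two symbols other than $c_i$, and put $\Pi_i=P_i^{c_i,a_i}$. In coordinate $i$, the range of $I-\Delta_i$ is spanned by $e_{c_i}$, which $I-\Pi_i$ kills. Hence $I-\Pi_i=(I-\Pi_i)\Delta_i$. Telescoping gives
$$g=\Pi_1\cdots\Pi_n\,g+\sum_{i=1}^n\Pi_1\cdots\Pi_{i-1}(I-\Pi_i)\,\Delta_ig.\tag{5}$$

Substitute (4) into (5). For $B\in\mathcal B_i$, let $d=|\{j<i:B_j\ne c_j\}|$. The function $\Pi_1\cdots\Pi_{i-1}(I-\Pi_i)\mathbf 1_B$ is nonzero with probability at most $2^{-d}$. When it is nonzero, it equals $\pm\mathbf 1_{B'}$ with $\operatorname{dist}(B,B')\le d+1$. In that case, put $B'$ in the new list with $m_{B'}=2^{d+1}m_B$. By (3), its coefficient satisfies the required bound.

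Let $S$ be the sum of these numbers $m_{B'}$. Then $\mathbb ES\le2n(5n)^{D-1}$. Fix the $a_i$ so that $S$ is at most this bound. The choice does not depend on $\mu$ or $g$.

The first term of (5) is $\beta_c\mathbf 1_c$ for some scalar $\beta_c$, where $c=(c_1,\dots,c_n)$. Applying $\mu$ to (5) gives
$$|\beta_c|\mu(c)\le|\mu(g)|+S^2\|g\|_{\mu,D}\le(1+S)^2\|g\|_{\mu,D}.$$
Add $c$ to the list with $m_c=1+S$. The total is $1+2S\le(5n)^D$. ∎

**Corollary 6.** Let $|\mathcal Q|<(3/2)^D$. There is a set $\mathcal Q^+$ of at most $M$ subcubes with the following property. If $\mu$ is smooth and $|\mu'(B)-\mu(B)|\le\varepsilon\mu(B)$ for all $B\in\mathcal Q^+$, then
$$|\mu'(Lg)-\mu(Lg)|\le\varepsilon M\|g\|_{\mu,D}\qquad(L\in\mathcal L_D,\ g\in\operatorname{span}\mathcal Q).$$
Moreover, $\|g\|_{\mu,D}>0$ for every nonzero $g\in\operatorname{span}\mathcal Q$.

*Proof.* Take all subcubes within distance $D$ of a member of $\mathcal B$. There are at most $(5n)^D(2n+1)^D\le M$ of them. By Lemma 5 and (3), the difference is at most
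$$\varepsilon4^D\sum_B|\beta_B|\mu(B)\le\varepsilon4^D(5n)^{2D}\|g\|_{\mu,D}=\varepsilon M\|g\|_{\mu,D}.$$
If $\|g\|_{\mu,D}=0$, then all $\beta_B$ vanish, so $g=0$. ∎

### 3.2 Proof of Proposition 4

Let $\xi=(\xi_L)_{L\in\mathcal L_D}$ be a standard Gaussian vector. Define $\tilde\mu$ by
$$\tilde\mu(g)=\mu(g)+M^{-3}\sum_{L\in\mathcal L_D}\xi_L\,\mu(Lg).$$
Since $\mathbb E\|\xi\|_2^2\le M$, we have $\|\xi\|_2\le M$ with probability at least $1-1/M$. On this event, (3) gives
$$|\tilde\mu(x)-\mu(x)|\le M^{-2}\,|\mathcal L_D|^{1/2}\,4^D\mu(x)\le\mu(x)/M.$$
This proves (a).

**A density comparison.** Suppose $\mu,\mu',\mathcal Q$ satisfy the hypotheses of Corollary 6 with $\varepsilon=4M^{-8}$. Fix a list of $d$ members of $\mathcal Q$ with linearly independent indicators. The answers of $\tilde\mu$ and of $\tilde\mu'$ to this list are Gaussian vectors. We claim that they have densities $f$ and $f'$, and that
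$$|\log f'(y)-\log f(y)|=O(M^{-2})\tag{6}$$
whenever $y$ is the answer vector of $\tilde\mu$ for some $\xi$ with $\|\xi\|_2\le M$.

Put $\Phi_\mu(g)=(\mu(Lg))_{L\in\mathcal L_D}$. By Corollary 6, this map is injective on the span of the list, so $d\le M$. Choose a basis $g_1,\dots,g_d$ of that span for which the vectors $\Phi_\mu(g_j)$ are orthonormal. Let $A$ and $A'$ be the matrices with rows $\Phi_\mu(g_j)$ and $\Phi_{\mu'}(g_j)$. Corollary 6 gives
$$\|A'-A\|_{\rm op}\le\varepsilon M|\mathcal L_D|^{1/2}\le4M^{-6}.$$

Let $z$ be $M^3$ times the unit vector indexed by the identity operator. After a common invertible linear change of variables, the two laws are $N(Az,I)$ and $N(A'z,\Sigma)$, where $\Sigma=A'A'^{\top}$. We have
$$\|\Sigma^{-1}-I\|_{\rm op}=O(M^{-6}),\qquad|\log\det\Sigma|=O(M^{-5}),\qquad\|A'z-Az\|_2=O(M^{-3}).$$
The point $y$ becomes $Az+A\xi$, with $\|A\xi\|_2\le M$. Substituting into the two Gaussian densities proves (6).

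**The simulator.** Fix the random seed of $\mathcal A$. We may assume that its queries have linearly independent indicators, since it can compute the answer to a dependent query itself. Let $\mathcal Q_t$ be its list of queries in rounds $1,\dots,t$. In round $t$, the simulator $\mathcal A'$ does the following.

1. Query $\hat\mu$ on $\mathcal Q_t^+$.
2. In a fixed enumeration of the rational smooth measures, find the first $\mu_t$ with $|\log\mu_t-\log\hat\mu|\le2M^{-8}$ on $\mathcal Q_t^+$. One exists because $\mu$ is a limit of rational smooth measures.
3. Draw the new answers from the law of the Gaussian vector $(\tilde\mu_t(Q))_{Q\in\mathcal Q_t}$, conditioned on the answers already given to $\mathcal Q_{t-1}$. Pass them to $\mathcal A$.

On $\mathcal Q_t^+$ we have $|\mu_t-\mu|\le4M^{-8}\mu$. Thus (6) applies to $\mu$ and $\mu_t$, for both lists $\mathcal Q_t$ and $\mathcal Q_{t-1}$.

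A full answer sequence $y$ determines the lists $\mathcal Q_t$ and the measures $\mu_t$. Treating these lists as fixed, let $f_{\mu',t}(y)$ be the density of $(\tilde\mu'(Q))_{Q\in\mathcal Q_t}$ at the corresponding part of $y$, with $f_{\mu',0}=1$. There are finitely many possible lists, and the true run produces $y$ exactly when $\tilde\mu$ gives the answers $y$ on $\mathcal Q_r$. The true and simulated transcripts therefore have densities
$$\prod_{t=1}^r\frac{f_{\mu,t}(y)}{f_{\mu,t-1}(y)}\qquad\text{and}\qquad\prod_{t=1}^r\frac{f_{\mu_t,t}(y)}{f_{\mu_t,t-1}(y)}.$$
By (6), their ratio is $\exp(O(r/M^2))=1+O(1/M)$ on every transcript that arises from some $\xi$ with $\|\xi\|_2\le M$. These transcripts have true probability at least $1-1/M$. This proves (b). ∎

## 4. The lower bound for approximate queries

**Proposition 7.** Let $U\ge n$ and $1\le r\le10^{-5}\sqrt n/(\log U)^{3/2}$. There is a random triple consisting of a smooth measure $\mu$, a $(1/U)$-oracle $\hat\mu$ for $\mu$, and a set $\Omega\subseteq\{\pm1\}^n$, with the following properties.

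**(a)** With probability $1-o(1)$, the set $\Omega$ carries a $1-o(1)$ fraction of the mass of $\mu$.

**(b)** Every algorithm making at most $U$ queries to $\hat\mu$ in $r$ rounds outputs a point of $\Omega$ with probability $o(1)$.

### 4.1 The construction

Set
$$\kappa=\lceil22\log U\rceil,\quad p=e^{-\kappa},\quad R=\Big\lfloor\tfrac1{100}\sqrt{n/\kappa}\Big\rfloor,\quad h=100\kappa R,\quad s=100h.$$
Then $p\le U^{-22}$, $Rs\le n$, $R+1\le U$, and $\kappa r\le R/4$. In particular, $R\to\infty$. Fix disjoint blocks $I_1,\dots,I_R\subseteq[n]$, each of size $s$.

**The graph.** A *type* is a triple $\tau=(j,N,z)$ consisting of a block $j\in[R]$, a level $N\in\{h+1,\dots,2h\}$, and a codeword $z\in\{\pm1\}^{I_j}$. Independently for each type, the graph $G$ has a Poisson number of vertices of that type, with mean
$$\lambda_\tau=\frac{e^N}{h\,2^s}.$$
Each pair of vertices in different blocks is an edge independently with probability $p$. There are no edges within a block, so cliques have at most $R$ vertices. The empty set counts as a clique.

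**The measure.** The *activity* of a vertex $v$ of type $\tau=(j,N,z)$ at a subcube $Q$ is
$$a_v(Q)=a_\tau(Q)=e^{-N}\prod_{i\in I_j}\Big(1+\frac{z_iQ_i}2\Big).$$
For a clique $K$, define
$$W_Q(K)=p^{-\binom{|K|}2}\prod_{v\in K}a_v(Q),\qquad F(Q)=\sum_{K\text{ clique}}W_Q(K),\qquad\pi_Q(K)=\frac{W_Q(K)}{F(Q)}.$$
Non-cliques have weight zero. Put $\mu(x)=2^{-n}F(x)$.

A clique has at most one vertex per block. So $\mu$ is smooth and $F$ is multilinear. Multilinearity gives $\mu(Q)=2^{-|Q|}F(Q)$, where $|Q|$ is the number of fixed coordinates.

The product in the definition of $a_\tau(Q)$ has average $1$ over $z$. Also, for fixed $(j,z)$, at most $b+1$ levels put $\log a_\tau(Q)$ in a given interval of length $b$. Hence, for every $Q$ and every interval $\mathcal I$ of length $b$,
$$\sum_\tau\lambda_\tau a_\tau(Q)=R,\qquad\sum_{\tau:\ \log a_\tau(Q)\in\mathcal I}\lambda_\tau a_\tau(Q)\le\frac{R(b+1)}h=\frac{b+1}{100\kappa}.\tag{7}$$

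The second bound drives the proof. We will show that $m$ vertices can extend a nearly largest known clique in one round only if their log-activities lie in a common interval of length $O(m\kappa)$. By (7), this is exponentially unlikely in $m$. The argument needs $h\gtrsim\kappa R$ levels per block, and hence $n\gtrsim\kappa R^2$ coordinates.

**The oracle.** Independently of $G$, choose independent uniform offsets $o_Q\in[0,1)$. Let $\log\hat\mu(Q)$ be the largest point of the grid $(\mathbb Z+o_Q)/U$ that is at most $\log\mu(Q)$.

**The set.** Let $\Omega$ consist of the points $x$ for which some clique $K$ with $|K|>R/4$ has $a_v(x)\ge e^h$ for all $v\in K$.

### 4.2 Proof of Proposition 7(a)

Write $W=W_{(0,\dots,0)}$, and let $Z=\sum_KW(K)$ be the total mass of $\mu$. Then $\mu=\sum_KW(K)\nu_K$, where $\nu_K$ is a product distribution. Under $\nu_K$, each coordinate in the block of a vertex $v\in K$ agrees with the codeword of $v$ with probability $3/4$. All other coordinates are uniform.

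For any set of blocks, the expected total weight of the cliques occupying exactly those blocks is $1$. Thus $\mathbb EZ=2^R$. By Hoeffding's inequality, the cliques of size at most $R/4$ have expected total weight at most $2^Re^{-R/8}$.

For the second moment, first condition on the vertices. If $K,K'$ each have at most one vertex per block, averaging over the edges gives
$$\mathbb E[W(K)W(K')]=p^{-\binom{|K\cap K'|}2}\prod_{v\in K}e^{-N_v}\prod_{v\in K'}e^{-N_v}.$$
The first factor is at most $e^{\kappa R|K\cap K'|}$. With this bound, the expected sum over $K,K'$ factors over the blocks. In a given block there are four ways not to share a vertex: neither set uses the block, only $K$ does, only $K'$ does, or they use distinct vertices. Each contributes $1$. A shared vertex contributes at most $e^{\kappa R-h}$. Hence
$$\mathbb EZ^2\le(4+e^{\kappa R-h})^R=(1+o(1))4^R.$$
By Chebyshev's and Markov's inequalities, with probability $1-o(1)$ the cliques of size greater than $R/4$ carry a $1-o(1)$ fraction of $Z$.

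Finally, let $x\sim\nu_K$ and $v\in K$. Then $\log a_v(x)+N_v$ is a sum of $s$ independent variables. Each has range of length $\log3$ and mean $\frac34\log\frac32+\frac14\log\frac12>0.13$. By Hoeffding's inequality, the sum is less than $3h=0.03s$ with probability at most $e^{-h}$. Since $N_v\le2h$, every clique with $|K|>R/4$ has $\nu_K(\Omega)\ge1-Re^{-h}$. This proves (a). ∎

### 4.3 Hidden vertices

Fix an algorithm as in (b). Let $\mathcal Q_t$ be the set of its queries in rounds $1,\dots,t$, with $\mathcal Q_0=\emptyset$. Define measures on cliques and on pairs of cliques by
$$\sigma_t=\sum_{Q\in\mathcal Q_t}\pi_Q,\qquad\rho_t=\sum_{Q\in\mathcal Q_t}\pi_Q\otimes\pi_Q.$$
Each has total mass at most $U$.

For a measure $\sigma$ on cliques, write $\sigma[C]$ for the mass of the cliques containing $C$. Write $\sigma[C;\bar v]$ for the mass of those containing $C$ but not $v$. We omit braces around single vertices. Call $v$ *$t$-hidden* if
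$$\sigma_{t-1}[v]\le U^{-5}.$$

Call the run *safe* if $\log\mu(Q)-\log\hat\mu(Q)\ge U^{-3}$ for all $Q\in\mathcal Q_r$. When $Q$ is first queried, this difference is uniform on $[0,1/U)$ given $G$ and the past. So the run is safe with probability at least $1-1/U$.

We will compare runs on different graphs, always using the same offsets and the same random seed.

**Lemma 8.** Suppose the run on $G$ is safe. Obtain $G'$ by deleting at most $R$ vertices that are $t$-hidden, or by deleting one edge incident to a $t$-hidden vertex. If $t\le r$, the two runs make the same queries in rounds $1,\dots,t$. If $t=r+1$, they have the same output.

*Proof.* For $Q\in\mathcal Q_{t-1}$, the deleted cliques have $\pi_Q$-mass at most $RU^{-5}\le U^{-4}$. Thus $\log\mu(Q)$ decreases by at most $U^{-3}$, and by safety its rounded value is unchanged. Now use induction on the round. ∎

We use the Mecke formula for Poisson processes [11] in the following form. For a nonnegative function $f$ that is invariant under relabeling vertices,
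$$\mathbb E\sum_{A\subseteq V(G),\ |A|=m}f(G,A)=\frac1{m!}\sum_{\tau_1,\dots,\tau_m}\lambda_{\tau_1}\cdots\lambda_{\tau_m}\,\mathbb Ef(G'+A,A).\tag{8}$$
On the right, $G'$ has the law of $G$, and $A$ consists of $m$ new vertices of the given types, with fresh random edges.

To verify (8), generate $G$ from a Poisson number $Y$ of vertices with independent types, where $Y$ has mean $\lambda=\sum_\tau\lambda_\tau$. Then use $\binom{k+m}m\Pr[Y=k+m]=\frac{\lambda^m}{m!}\Pr[Y=k]$.

### 4.4 Four first-moment estimates

Fix $t\in[r]$ and put $k=\kappa(t-1)$. In this subsection, "hidden" means $t$-hidden.

Let $\mathcal F(G)$ consist of the empty set and all vertex sets $C$ such that, in the run on $G$,
$$\rho_{t-1}\{(K,K'):C\subseteq K\cap K',\ |K\cap K'|\le k\}\ge U^{-14}.$$
Every member has size at most $k$. A pair $(K,K')$ contributes to at most $\binom kj$ sets of size $j$. So for every graph $G$ and every $j\le k$,
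$$|\{C\in\mathcal F(G):|C|=j\}|\le U^{15}\binom kj\le U^{15+k-j}.\tag{9}$$

Define four random variables, with $Q$ ranging over $\mathcal Q_t$.

* **Accidental edges.** Summing over ordered adjacent pairs $(u,v)$ with $v$ hidden, let
$$X_1=\sum_{(u,v)}\sigma_t[v;\bar u]\,\sigma_t[u;\bar v].$$
* **Low activity.** Let
$$X_2=\sum_Q\ \sum_{v\text{ hidden}}(\pi_Q\otimes\pi_Q)\{(K,K'):v\in K\cap K',\ a_v(Q)\le p^{|K\cap K'|}\}.$$
* **Similar activities.** Let $X_3=\sum_Q\sum_{\ell=1}^R\sum_A\pi_Q[A]$. Here $A$ ranges over the sets of hidden vertices with $\kappa\le|A|\le R$ and
$$p^\ell\le a_v(Q)\le p^{\ell-2|A|}\qquad\text{for all }v\in A.$$
* **High activity.** Let $X_4$ count the triples $(Q,v,C)$ such that $v$ is hidden, $C\in\mathcal F(G-v)$, $v$ is adjacent to all of $C$, and $a_v(Q)\ge p^{2|C|-k-1}$.

**Lemma 9.** With probability $1-O(1/U)$, the run is safe and, for every $t\in[r]$,
$$X_1\le U^{-16},\qquad X_2+X_3\le U^{-14},\qquad X_4=0.$$

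*Proof.* Write $\mathbb E_sX=\mathbb E[X\mathbf 1_{\rm safe}]$. In each case we use Lemma 8 to replace the queries by those of the run on a smaller graph $G'$. We then drop the conditions "safe" and "hidden". Primes denote quantities computed in $G'$.

*Accidental edges.* Condition on the vertices, and let $G'$ be $G$ without the edge $uv$. Deleting this edge can only increase $\pi_Q(K)$ for cliques that do not contain both endpoints. So the term for $(u,v)$ is at most $\mathbf 1[uv\in G]\,\sigma'_t[u]\,\sigma'_t[v]$.

The graph $G'$ is independent of whether $uv$ is an edge, and it has the law of $G$ conditioned on that edge being absent. The expectation of the term is therefore at most $\frac p{1-p}\mathbb E(\sigma_t[u]\sigma_t[v])$. Since $\sum_v\sigma_t[v]\le UR$,
$$\mathbb E_sX_1\le2pU^2R^2\le2U^{-18}.$$

For the next two estimates, note that if $G'=G-A$ and $J$ is a clique of $G'$, then $F\ge F'$ gives
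$$\pi_Q(J\cup A)\le\pi'_Q(J)\,p^{-|A||J|-\binom{|A|}2}\,\mathbf 1[J\cup A\text{ is a clique}]\prod_{v\in A}a_v(Q).\tag{10}$$

*Low activity.* Take $G'=G-v$. Apply (10) to $K=J\cup\{v\}$ and $K'=J'\cup\{v\}$, and bound one of the two factors $a_v(Q)$ by $p^{|J\cap J'|+1}$. The term for $(Q,v)$ is at most
$$p\,a_v(Q)\sum_{J,J'}\pi'_Q(J)\pi'_Q(J')\,p^{-|J\cup J'|}\,\mathbf 1[v\text{ is adjacent to all of }J\cup J'].$$
Its average over fresh edges at $v$ is at most $p\,a_v(Q)$. By (8) and (7),
$$\mathbb E_sX_2\le URp\le U^{-20}.$$

*Similar activities.* Fix $\ell$ and $m=|A|$, and take $G'=G-A$. Sum (10) over $J$ and average over fresh edges at $A$. The result is at most $\prod_{v\in A}a_v(Q)$. Each $\log a_v(Q)$ is restricted to a fixed interval of length $2m\kappa$. By (8) and (7), the contribution of $(\ell,m)$ is at most
$$\frac U{m!}\Big(\frac{2m\kappa+1}{100\kappa}\Big)^m\le U\Big(\frac{3e}{100}\Big)^m\le Ue^{-m}\le Up.$$
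Hence $\mathbb E_sX_3\le UR^2p\le U^{-19}$.

*High activity.* Take $G'=G-v$. By (7), the types with $a_\tau(Q)\ge\alpha$ satisfy $\sum\lambda_\tau\le R/\alpha$. A new vertex is adjacent to all of a given $j$-set with probability at most $p^j$. By (8) and (9),
$$\mathbb E_sX_4\le\sum_{j=0}^kU\cdot U^{15+k-j}\cdot p^j\cdot Rp^{k+1-2j}=U^{16}Rp\sum_{j=0}^k(Up)^{k-j}\le2U^{-5}.$$

Markov's inequality and a union bound over $t\le r\le U$ complete the proof. ∎

### 4.5 Known cliques grow slowly

Assume the event of Lemma 9 throughout this subsection. The arguments here are deterministic. We first show that a clique has noticeable mass as soon as each of its vertices does.

**Lemma 10.** Let $t\le r$ and $0<\delta\le U^{-5}$. If $C$ is a nonempty clique and $\sigma_t[u]\ge\delta$ for all $u\in C$, then $\sigma_t[C]\ge\delta-U^{-7}$.

*Proof.* Interpolate the measures $\sigma_0=0,\sigma_1,\dots,\sigma_r$ linearly to real times. They are nondecreasing in time. Choose $y\in(0,t]$ with $\min_{u\in C}\sigma_y[u]=\delta$, and let $v$ attain the minimum. Then $v$ is $\lceil y\rceil$-hidden.

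For any other $u\in C$, the inequality $\sigma_y[v]\le\sigma_y[u]$ gives $\sigma_y[v;\bar u]\le\sigma_y[u;\bar v]$. The product of these two quantities is at most $U^{-16}$, by the bound on $X_1$ at time $\lceil y\rceil$. Hence $\sigma_y[v;\bar u]\le U^{-8}$, and
$$\sigma_t[C]\ge\sigma_y[C]\ge\sigma_y[v]-\sum_{u\in C\setminus\{v\}}\sigma_y[v;\bar u]\ge\delta-U^{-7}.\qquad∎$$

**Lemma 11.** For $0\le t\le r$,
$$\rho_t\{(K,K'):|K\cap K'|>\kappa t\}\le U^{-14}.\tag{11}$$
Moreover, every clique with no $(r+1)$-hidden vertex has size at most $\kappa r$.

*Proof.* We begin with a consequence of (11). Suppose a family $\mathcal E$ of cliques has $\sigma_t(\mathcal E)\ge U^{-6}/2$. Cauchy–Schwarz gives $\rho_t(\mathcal E\times\mathcal E)\ge U^{-13}/4\ge2U^{-14}$. So whenever (11) holds at time $t$,
$$\sigma_t(\mathcal E)\ge\tfrac12U^{-6}\quad\Longrightarrow\quad\rho_t\{(K,K')\in\mathcal E\times\mathcal E:|K\cap K'|\le\kappa t\}\ge U^{-14}.\tag{12}$$

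We prove (11) by induction. It is trivial for $t=0$. Assume it at time $t-1$, and put $k=\kappa(t-1)$. Let $O$ be a clique of size $\ell>k+\kappa$.

*Step 1: split $O$ into old and new vertices.* Put $\gamma=U^{-6}$. Since $|O|\le R$, there is an $i\in[R+1]$ such that no value $\sigma_{t-1}[v]$ with $v\in O$ lies in the open interval $((i-1)\gamma,i\gamma)$. Set
$$C=\{v\in O:\sigma_{t-1}[v]\ge i\gamma\},\qquad A=O\setminus C.$$
We have $i\gamma\le U^{-5}$. Every $v\in A$ satisfies $\sigma_{t-1}[v]\le(i-1)\gamma$, and so is $t$-hidden.

*Step 2: $|C|\le k$, and $C\in\mathcal F(G-v)$ for every $v\in A$.* This is immediate if $C$ is empty. Otherwise, Lemma 10 gives $\sigma_{t-1}[C]\ge(i-\frac12)\gamma$. Applying (12) at time $t-1$ to the cliques containing $C$ shows that $|C|\le k$.

For $v\in A$, we also have $\sigma_{t-1}[C;\bar v]\ge\gamma/2$. Apply (12) to the cliques containing $C$ but not $v$. Deleting $v$ leaves $\mathcal Q_{t-1}$ unchanged by Lemma 8, and can only increase the probabilities $\pi_Q$ of these cliques. Thus $C\in\mathcal F(G-v)$.

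*Step 3: bound the activities in $A$.* Put $m=|A|=\ell-|C|$. Then $m>\kappa+k-|C|\ge\kappa$. Since $X_4=0$, every $v\in A$ and $Q\in\mathcal Q_t$ satisfy
$$a_v(Q)<p^{2|C|-k-1}\le p^{|C|-m}=p^{\ell-2m}.$$

*Step 4: count pairs with large overlap.* Consider $Q\in\mathcal Q_t$ and cliques $K,K'$ with $|K\cap K'|>\kappa t$. Apply Steps 1–3 to $O=K\cap K'$. If some $v\in A$ has $a_v(Q)\le p^\ell$, then $(Q,K,K')$ is counted in $X_2$. Otherwise, $K$ contains a set $A$ that occurs with $Q$ in the sum defining $X_3$. The left side of (11) is therefore at most $X_2+X_3\le U^{-14}$. This completes the induction.

Finally, let $C$ be a nonempty clique with no $(r+1)$-hidden vertex. Lemma 10 gives $\sigma_r[C]\ge U^{-5}-U^{-7}$, so (12) gives $|C|\le\kappa r$. ∎

### 4.6 Proof of Proposition 7(b)

Let $x$ be the output. Suppose that $x\in\Omega$ and that the event of Lemma 9 holds. The clique witnessing $x\in\Omega$ has size greater than $R/4\ge\kappa r$. By Lemma 11, it contains an $(r+1)$-hidden vertex $v$, and this vertex has $a_v(x)\ge e^h$.

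By Lemma 8, $x$ is also the output of the run on $G-v$. By (8) and (7), the expected number of vertices $v$ whose activity at the output of the run on $G-v$ is at least $e^h$ is at most $Re^{-h}$. Therefore
$$\Pr[x\in\Omega]\le O(1/U)+Re^{-h}=o(1).\qquad∎$$

## 5. Proof of Theorem 2

Let $\mathcal A$ make at most $T$ counting queries in $r$ rounds. Add a query for the total mass in the first round, and divide all answers by it. The resulting algorithm makes at most $T+1$ exact queries. On a positive measure, it behaves as $\mathcal A$ does on the normalized distribution. On answers inconsistent with every positive measure, let it halt with an arbitrary output. We continue to call it $\mathcal A$.

Set
$$D=\lfloor\log_{3/2}(T+1)\rfloor+1,\qquad M=(10n)^{2D},\qquad U=M^8.$$
Then $\log U=O(\log n\log T)$. For a sufficiently small absolute constant $c$, the hypothesis of Proposition 7 holds.

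Draw $(\mu,\hat\mu,\Omega)$ from Proposition 7, and then draw $\tilde\mu$ from Proposition 4. The simulator $\mathcal A'$ makes at most $rM\le U$ queries to $\hat\mu$ in $r$ rounds, so it outputs a point of $\Omega$ with probability $o(1)$. By Proposition 4(b), the same holds for $\mathcal A$ run on $\tilde\mu$. By Markov's inequality, for a $1-o(1)$ fraction of the pairs $(\tilde\mu,\Omega)$, the output lies in $\Omega$ with probability $o(1)$ over the algorithm's own randomness.

By Propositions 4(a) and 7(a), with probability $1-o(1)$ the measure $\tilde\mu$ is positive and gives $\Omega$ a $1-o(1)$ fraction of its mass.

Fix a pair $(\tilde\mu,\Omega)$ with both properties, and normalize $\tilde\mu$. On this target, the event $\Omega$ shows that the output of $\mathcal A$ has total variation error $1-o(1)$. ∎
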